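\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\title{A relative form of Ih's conjecture on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G50, 11J86, 14G40, 14J27}
\keywords{Elliptic surfaces, integral points, specialization, canonical heights, linear forms in logarithms}

\begin{document}

\begin{abstract}
Independent sections of a non-isotrivial elliptic surface over a number field become dependent at infinitely many algebraic parameters. We prove that only finitely many of these are $S$-integral with respect to a given parameter at which the sections stay independent. The proof rests on a bound for the proportion of Galois conjugates in a small disc. It also applies to curves in tori, and in abelian schemes without isotrivial elliptic factors.
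\end{abstract}

\maketitle

\section{Introduction}

Torsion points tend to obey the same finiteness theorems as rational points, although their degrees are unbounded. In this spirit, Ih conjectured an analogue of Siegel's theorem: the torsion points of an abelian variety that are integral with respect to a non-special divisor should not be Zariski dense. Baker, Ih and Rumely \cite{BIR} proved this for an elliptic curve, and also for the multiplicative group. It is natural to ask whether their theorem survives when the elliptic curve moves in a family, and when torsion is replaced by an arbitrary linear relation between several points. We show that it does.

Let $B$ be a curve over a number field $K$, let $(E_t)_{t\in B}$ be a non-isotrivial family of elliptic curves, and let $P_1,\dotsc,P_m$ be independent sections. An algebraic parameter $t$ is \emph{exceptional} if
\begin{equation}\label{eq:relation}
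  a_1P_1(t)+\dotsb+a_mP_m(t)=0
\end{equation}
for some nonzero $a\in\Z^m$. Fix a parameter $\alpha$ that is not exceptional and a finite set $S$ of places. The parameter $t$ is \emph{$S$-integral} with respect to $\alpha$ if none of its conjugates is congruent to $\alpha$ modulo a prime outside $S$.

Much is known about exceptional parameters. They form an infinite set of bounded height \cite{Sil83}, only finitely many satisfy two independent relations \cite{MZ,BC16}, and their Galois orbits obey equidistribution theorems \cite{DM20,DM24}. Equidistribution does not decide questions of integrality, because a few conjugates lying extremely close to $\alpha$ can carry a definite share of the height \cite{Aut}. Baker, Ih and Rumely rule this out using the Galois action on the torsion of a fixed curve, and Grant and Ih \cite{GI} treat division points, again on a fixed curve. For the family of unicritical polynomials, Benedetto and Ih \cite{BI} assume that $\alpha$ avoids the bifurcation locus, so that the difficulty does not arise. Here the exceptional parameters do accumulate at $\alpha$, and we assume nothing about their Galois groups.

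We use the group law of the fibres instead. A relation \eqref{eq:relation} produces many points of very small height on $E_t$. At each conjugate of $t$ near $\alpha$, a suitable choice of these points forms a cluster, and the product formula limits how often that can happen (Proposition~\ref{prop:count}). Combined with lower bounds for elliptic logarithms and an inequality of Zhang, this gives our main result (Theorem~\ref{thm:main}). If $I_S(t)$ is the intersection number of $t$ and $\alpha$ outside $S$, normalized by the degree of $t$, then
\begin{equation}\label{eq:intro}
  \boxed{\;I_S(t)\;\geq\;\frac{\hh\big(a_1P_1(\alpha)+\dotsb+a_mP_m(\alpha)\big)}{\hh\big(a_1P_1+\dotsb+a_mP_m\big)}-o(1)\;}
\end{equation}
as $t$ runs through the exceptional parameters. The numerator is a canonical height over $K$ and the denominator is a canonical height over the function field. Their ratio is bounded below by a positive constant. Therefore \emph{only finitely many exceptional parameters are $S$-integral with respect to $\alpha$}. To our knowledge, this is new for non-isotrivial families even when $m=1$.

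For example, over $\Q(t)$ the minimal polynomials of the exceptional parameters take at $\alpha$ values whose greatest prime factor tends to infinity (Corollary~\ref{cor:prime}). We also obtain the finiteness statement for curves in abelian schemes without isotrivial elliptic factors (Corollary~\ref{cor:abelian}), and for the points where a curve in a torus meets algebraic subgroups (Theorem~\ref{thm:torus}).

All these results concern curves. They do not settle Ih's conjecture for divisors in higher dimension, on which we comment in \S\ref{sec:remarks}.

\section{Exceptional parameters}

\subsection{Setting}\label{sec:setting}

For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value of $\Kb_v$ that extends the usual one on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. We write $h$ for the absolute logarithmic Weil height. On $\R^m$, both $|\cdot|$ and $\dist$ refer to the sup norm.

Let $B$ be a smooth, projective, geometrically connected curve over $K$. For $t\in B(\Kb)$ and a function $f$ on $B(\Kb_v)$, we put
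\[
  \Av_v(f;t)=\frac{1}{[K(t):K]}\sum_{\sigma} f(\sigma t),
\]
where $\sigma$ runs through the $K$-embeddings of $K(t)$ in $\Kb_v$. The points $\sigma t$ are the \emph{conjugates of $t$ at $v$}.

Let $E$ be an elliptic curve over $K(B)$, with good reduction on a dense open subset $B^\circ$ of $B$, and let $P_1,\dotsc,P_m\in E(K(B))$. For $b\in\Z^m$ and $t\in B^\circ(\Kb)$, put
\[
  P_b=b_1P_1+\dotsb+b_mP_m,\qquad q(b)=\hh(P_b),\qquad q_t(b)=\hh(P_b(t)).
\]
The canonical heights are normalized to be close to $\frac12\deg x$ and $\frac12h(x)$ respectively. Both $q$ and $q_t$ extend to positive semidefinite quadratic forms on $\R^m$.

A \emph{relation} at $t$ is a nonzero $a\in\Z^m$ with $P_a(t)=0$. If there is one, then $t$ is \emph{exceptional}, and $N(t)$ denotes the least norm of a relation at $t$. Conjugate points have the same relations. We make two standing assumptions:
\begin{enumerate}
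  \item[(A)] the form $q$ is positive definite;
  \item[(B)] $\alpha\in B^\circ(K)$ is a point that is not exceptional.
\end{enumerate}
By (B), the form $q_\alpha$ is positive definite. When $E$ is not isotrivial, (A) follows from (B) by the Lang--N\'eron theorem. Assumption (A) also holds when $B$ is an elliptic curve, $E$ is the constant family with fibre $B$, $m=1$ and $P_1$ is the diagonal. This is the case treated in \cite{BIR}.

Since $P_a\neq0$ for $a\neq0$, each $a$ is a relation at finitely many points only. Hence $N(t)\to\infty$ along any sequence of distinct exceptional parameters.

Our results allow finitely many exceptions, so we may shrink $B^\circ$ around $\alpha$. We do so in order to have an equation $y^2=x^3+Fx+G$ with $F$ and $G$ regular, and the discriminant invertible, on $B^\circ$. For $b\neq0$, let $\varphi_b\colon B\to\PP^1$ be the map $x(P_b)$.

\subsection{Heights}

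\begin{lemma}\label{lem:heights}
There is a constant $c_1$ such that, for every nonzero $b\in\Z^m$ and every $t$ that is exceptional or equal to $\alpha$,
\begin{equation}\label{eq:compare}
  \big|q(b)-\tfrac12\deg\varphi_b\big|\leq c_1,\qquad
  \big|q_t(b)-\tfrac12h(\varphi_b(t))\big|\leq c_1,\qquad
  h(j(E_t))\leq c_1 .
\end{equation}
Moreover, if $a$ is a relation at $t$, then for every $u\in\R^m$,
\begin{equation}\label{eq:tube}
  q_t(u)\leq c_1\dist(u,\R a)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h_B\geq1$ be a Weil height of degree one on $B$. Over a number field or a function field, $|\hh-\frac12h\circ x|$ is at most a constant times one plus the height of the Weierstrass coefficients \cite{Zim}. This gives the first inequality, and it gives the second with $O(h_B(t))$ in place of $c_1$, for all $t\in B^\circ(\Kb)$. Clearly $h(j(E_t))=O(h_B(t))$.

We recall Silverman's argument \cite{Sil83} that $h_B$ is bounded on exceptional parameters. For fixed $b$, we have $h(\varphi_b(t))/h_B(t)\to\deg\varphi_b$ as $h_B(t)\to\infty$. So the upper limit of $|q_t(b)/h_B(t)-q(b)|$ is bounded independently of $b$. It is homogeneous of degree two in $b$, hence zero. By (A), the form $q_t$ is positive definite once $h_B(t)$ is large, and then $t$ is not exceptional. This proves \eqref{eq:compare}.

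It follows that the numbers $\hh(P_i(t))$ are bounded on exceptional parameters, so $q_t(u)\leq c_1|u|^2$ after increasing $c_1$. A relation lies in the kernel of $q_t$, which gives \eqref{eq:tube}.
\end{proof}

\subsection{Integrality}\label{sec:integrality}

Fix a regular projective model $\mathcal B$ of $B$ over the ring of integers of $K$, and let $\bar\alpha$ be the closure of $\alpha$. At a finite place $v$, the section $\bar\alpha$ meets the fibre at a smooth point. Let $z_v\in K(B)$ be a local equation of $\bar\alpha$ at that point. It identifies the points of $B(\Kb_v)$ that have the same reduction as $\alpha$ with the open unit disc. Put $i_v=-\log|z_v|_v$ on this disc and $i_v=0$ elsewhere.

Let $S$ be a finite set of places containing the archimedean ones. For $t\neq\alpha$, define
\[
  I_S(t)=\sum_{v\notin S}n_v\Av_v(i_v;t)\geq0 .
\]
The point $t$ is \emph{$S$-integral with respect to $\alpha$} if $I_S(t)=0$. Another model would give the same functions $i_v$ at almost all places.

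For archimedean $v$, let $z_v\in K(B)$ be any function with a simple zero at $\alpha$. For each $v\in S$, let $U_v\subset B^\circ(\Kb_v)$ be a neighbourhood of $\alpha$ that $z_v$ identifies with a closed disc of radius $\rho<1$. We will decrease $\rho$ finitely many times.

\section{Conjugates near $\alpha$}

In this section we fix $v\in S$ and drop it from $z_v$, $U_v$ and $|\cdot|_v$. The letter $C$ denotes constants that depend only on the fixed data.

\subsection{Logarithms of the sections}\label{sec:logs}

For an elliptic curve over $\Kb_w$, let $\lambda_w$ be its N\'eron function, normalized as in \cite[Theorem~VI.1.1]{Sil94}. If $P_b(t)\neq0$, then
\begin{equation}\label{eq:decomposition}
  q_t(b)=\sum_w n_w\Av_w(\lambda_w\circ P_b;t).
\end{equation}
We need to know how the points $P_b(s)$ move with $s\in U$, uniformly in $b$.

\subsubsection{Archimedean places}
On a neighbourhood of $U$, choose a holomorphic basis $\omega_1,\omega_2$ of the periods of $E_s$ and holomorphic elliptic logarithms $\ell_i$ of the $P_i$. Let $\beta_b(s)\in\R^2$ be the coordinates of $\sum_i b_i\ell_i(s)$ in the basis $\omega_1(s),\omega_2(s)$. They are linear in $b$ and real-analytic in $s$, so
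\begin{equation}\label{eq:betti}
  |\beta_b(s)|\leq C|b|,\qquad |\beta_b(s)-\beta_b(\alpha)|\leq C\,|b|\,|z(s)| .
\end{equation}

\subsubsection{Finite places}
Let $p$ be the residue characteristic. Rescaling the Weierstrass equation by a constant and shrinking $U$, we may assume that $F(s)$ and $G(s)$ are integral for all $s\in U$. The origin and the points with $|x|>p^4$ then form a subgroup $W_s$ of the formal group of $E_s$. By \cite[Theorem~VI.4.1]{Sil94},
\begin{equation}\label{eq:deep}
  \lambda_v\geq\tfrac12\log|x|\geq1\quad\text{on } W_s\setminus\{0\}.
\end{equation}
Since $E_\alpha(K_v)$ is compact, there is an integer $k\geq1$ such that $kP_i(\alpha)\in W_\alpha$ for all $i$. Shrinking $U$, we have $kP_i(s)\in W_s$ for all $s\in U$.

Let $\ell_i(s)$ be the formal logarithm of $kP_i(s)$. In the parameter $\tau=-x/y$, the formal logarithm is $\sum_n \gamma_n\tau^n/n$ with $\gamma_n\in\Z[F,G]$. On $W_s$ we have $|\tau|<p^{-2}$, so $|\tau^{n-1}/n|\leq1$ and the series is a Lipschitz function of $(F,G,\tau)$. The functions $F$, $G$ and $\tau(kP_i)$ are regular at $\alpha$. After shrinking $U$ once more, we get
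\begin{equation}\label{eq:padic}
  |\ell_i(s)-\ell_i(\alpha)|\leq C|z(s)| .
\end{equation}

\begin{lemma}\label{lem:colour}
There are $r_0>0$ and a colouring of $\Z^m$ with finitely many colours that have the following property. If $b$ and $b'$ have the same colour, if $s\in U$ satisfies $|b-b'|\,|z(s)|\leq r_0$, and if $P_{b-b'}(s)\neq0$, then $\lambda_v(P_{b-b'}(s))\geq1$.
\end{lemma}

\begin{proof}
If $v$ is finite, colour $b$ by its class modulo $k$. Then $P_{b-b'}(s)\in W_s$, and \eqref{eq:deep} applies.

Let $v$ be archimedean. The expression of $\lambda_v$ in terms of the Weierstrass sigma function \cite[Theorem~VI.3.2]{Sil94} shows that it tends to $+\infty$ at the origin of $E_s$, uniformly for $s\in U$. So there is $\eta>0$ such that $\lambda_v\geq1$ at every nonzero point whose coordinates are within $2\eta$ of $\Z^2$. Cut $\R^2/\Z^2$ into finitely many pieces of diameter at most $\eta$, and colour $b$ by the piece that contains $\beta_b(\alpha)$. By \eqref{eq:betti}, we may take $r_0=\eta/C$.
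\end{proof}

\subsection{The closest conjugate}

We use the theory of linear forms in elliptic logarithms in the following weak form. See David \cite{Dav} for archimedean places and Gaudron \cite{Gau} for arbitrary places.

\begin{theorem}\label{thm:logs}
Let $E_0$ be an elliptic curve over $K$ and let $u_1,\dotsc,u_n$ be $v$-adic elliptic logarithms of points of $E_0(K)$. Periods are allowed if $v$ is archimedean. If $v$ is finite, the $u_i$ lie in the disc of convergence of the exponential. There is a constant $C$ such that, whenever $c\in\Z^n$ and $\Lambda=\sum_i c_iu_i$ is a logarithm of a point of infinite order,
\[
  \log|\Lambda|\geq-C(\log 3|c|)^C .
\]
\end{theorem}

\begin{proposition}\label{prop:separation}
If $t$ is exceptional and $s\in U$ is a conjugate of $t$, then
\[
  \log|z(s)|\geq-C(\log3N(t))^C .
\]
\end{proposition}

\begin{proof}
Let $a$ be a relation of norm $N=N(t)$. It is also a relation at $s$, and therefore nearly one at $\alpha$. More precisely, if $v$ is archimedean, then $(e_1,e_2)=\beta_a(s)$ lies in $\Z^2$ and has norm at most $CN$. By \eqref{eq:betti}, the number
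\[
  \Lambda=\sum_i a_i\ell_i(\alpha)-e_1\omega_1(\alpha)-e_2\omega_2(\alpha)
\]
satisfies $|\Lambda|\leq CN|z(s)|$. If $v$ is finite, then $\sum_i a_i\ell_i(s)=0$, so $\Lambda=\sum_ia_i\ell_i(\alpha)$ satisfies $|\Lambda|\leq C|z(s)|$ by \eqref{eq:padic}.

In both cases $\Lambda$ is a logarithm of a nonzero multiple of $P_a(\alpha)$, which has infinite order by (B). Theorem~\ref{thm:logs} gives the claim.
\end{proof}

\subsection{The number of conjugates in a disc}

A N\'eron function is nearly nonnegative on average over the differences of a finite set. Precisely, there is an absolute constant $c_0$ such that any distinct points $R_1,\dotsc,R_M$ of an elliptic curve over $\Kb_w$ with invariant $j$ satisfy
\begin{equation}\label{eq:elkies}
  \sum_{i\neq l}\lambda_w(R_i-R_l)\geq-c_0M\big(\log^+|j|_w+\delta_w\log2M\big),
\end{equation}
where $\delta_w=1$ if $w$ is archimedean and $\delta_w=0$ otherwise. This is due to Elkies and to Hindry and Silverman \cite{HS90}; see \cite{BP} for proofs at all places.

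Hindry and Silverman \cite{HS99} bound torsion subgroups by playing \eqref{eq:elkies} against a pigeonhole argument at one place. We follow that idea. The point here is that, by Lemma~\ref{lem:colour}, a single use of the pigeonhole principle serves all the conjugates near $\alpha$ at once.

For $0<r\leq\rho$, let $\nu_t(r)$ be the proportion of the conjugates $s$ of $t$ at $v$ that lie in $U$ and satisfy $|z(s)|\leq r$. Put $\kappa=1/(2m)$.

\begin{proposition}\label{prop:count}
For every exceptional $t$ and every $0<r\leq\rho$,
\[
  \nu_t(r)\leq C\big(r^\kappa+N(t)^{-\kappa}\big).
\]
\end{proposition}

\begin{proof}
Let $\chi$ be the number of colours in Lemma~\ref{lem:colour}, and let $Q\geq0$ be the largest integer such that
\begin{equation}\label{eq:Q}
  Q^m\leq\min\big(r_0/r,\;N(t)/2\big).
\end{equation}
If $Q<2\chi$, then $r^\kappa+N(t)^{-\kappa}$ is bounded below and there is nothing to prove. Assume that $Q\geq2\chi$.

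Let $a$ be a relation at $t$ and put $u=a/|a|$, so that some coordinate of $u$ is $\pm1$. For $0\leq i\leq Q^m$, let $b^{(i)}\in\Z^m$ be obtained from $iu$ by rounding each coordinate down. These vectors are distinct, and $|b^{(i)}-b^{(l)}|\leq|i-l|\leq Q^m$. The remainders $iu-b^{(i)}$ lie in a unit cube of dimension $m-1$, which we cut into $Q^{m-1}$ cubes of side $1/Q$. There is a set $J$ of
\[
  M=\lceil Q/\chi\rceil\geq2
\]
indices for which the remainders lie in the same small cube and the $b^{(i)}$ have the same colour.

Let $i\neq l$ be in $J$ and put $b=b^{(i)}-b^{(l)}$. We make three observations.
\begin{enumerate}
  \item[(i)] Since $0<|b|<N(t)$, we have $P_b(t)\neq0$.
  \item[(ii)] Since $|b-(i-l)u|\leq1/Q$, we have $q_t(b)\leq c_1/Q^2$ by \eqref{eq:tube}.
  \item[(iii)] If $s$ is one of the conjugates counted by $\nu_t(r)$, then $|b|\,|z(s)|\leq r_0$ by \eqref{eq:Q}. So $\lambda_v(P_b(s))\geq1$ by Lemma~\ref{lem:colour}.
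\end{enumerate}
Now average \eqref{eq:decomposition} over the $M(M-1)$ pairs $(i,l)$. At the conjugates counted by $\nu_t(r)$ we use (iii). At all other conjugates and places we use \eqref{eq:elkies}, which applies by (i). Together with (ii), this gives
\[
  \frac{c_1}{Q^2}\geq n_v\,\nu_t(r)-\frac{c_0}{M-1}\big(h(j(E_t))+\log2M\big).
\]
By \eqref{eq:compare}, we obtain $\nu_t(r)\leq C(\log Q)/Q\leq CQ^{-1/2}$. The claim follows from the maximality of $Q$.
\end{proof}

For $0<r\leq\rho$, put $L_{v,r}=\log^+(r/|z|)$ on $U$ and $L_{v,r}=0$ elsewhere.

\begin{corollary}\label{cor:tail}
As $t$ runs through a sequence of distinct exceptional parameters,
\[
  \limsup\Av_v(L_{v,r};t)\leq Cr^\kappa ,
\]
where $C$ depends neither on $r$ nor on the sequence.
\end{corollary}

\begin{proof}
Put $N=N(t)$. By Proposition~\ref{prop:separation}, $\nu_t(y)=0$ when $\log y<-C(\log3N)^C$. Proposition~\ref{prop:count} then gives
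\[
  \Av_v(L_{v,r};t)=\int_0^r\nu_t(y)\,\frac{dy}{y}\leq Cr^\kappa+CN^{-\kappa}(\log3N)^C ,
\]
and $N$ tends to infinity.
\end{proof}

\section{Heights on the base}

We now attach to the divisor $\alpha$ a height whose local terms in $S$ are supported in small discs, and we bound it from below on exceptional parameters.

\subsection{A metric concentrated near $\alpha$}\label{sec:metric}

A hermitian line bundle on a regular projective model of $B$ is called \emph{semipositive} if it has nonnegative degree on every vertical curve and nonnegative curvature. Fix $0<r<\rho$. We define a semipositive extension $\overline{\mathcal M}$ of $\mathcal O_B(\alpha)$ through the functions $g_v=-\log\|1\|_v$.

Let $v\in S$ be finite, with uniformizer $\varpi$. Blowing up the point where $\bar\alpha$ meets the fibre replaces the local equation $z_v$ by $z_v/\varpi$. We do this $e$ times, with $|\varpi|_v^e\leq r$, and we proceed in this way for each finite $v\in S$. On the resulting model, let $\mathcal M$ be the line bundle of the closure of $\alpha$. This divisor is horizontal and effective, so $\mathcal M$ has nonnegative degree on vertical curves. For finite $v\in S$, we have $g_v=\log^+|\varpi^e/z_v|_v$ on $U_v$ and $g_v=0$ elsewhere.

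Let $\psi$ be a smooth convex function on $\R$ with $\psi(y)=0$ for $y\leq0$ and $\psi(y)=y-1$ for $y\geq2$. For archimedean $v$, put $g_v=\psi(\log(r/|z_v|_v))$ on $U_v$ and $g_v=0$ elsewhere. This defines a smooth metric. Its curvature is nonnegative, because $g_v$ is subharmonic away from $\alpha$.

Thus $0\leq g_v\leq L_{v,r}$ for $v\in S$, and $g_v=i_v$ for $v\notin S$. The height $H_r$ attached to $\overline{\mathcal M}$ therefore satisfies, for $t\neq\alpha$,
\begin{equation}\label{eq:upper}
  H_r(t)=\sum_vn_v\Av_v(g_v;t)\leq I_S(t)+\sum_{v\in S}n_v\Av_v(L_{v,r};t).
\end{equation}

\subsection{A lower bound}

We divide arithmetic intersection numbers by $[K:\Q]$.

\begin{theorem}[{Zhang \cite[Theorem~6.3]{Zha92}, \cite[Theorem~5.2]{Zha95}}]\label{thm:zhang}
Let $\overline{\mathcal N}$ be a semipositive hermitian line bundle of degree $n>0$ on $B$, and let $\varepsilon>0$. Then all but finitely many $t\in B(\Kb)$ satisfy
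\[
  h_{\overline{\mathcal N}}(t)\geq\frac{\overline{\mathcal N}^2}{2n}-\varepsilon .
\]
\end{theorem}

We apply it to a perturbation of a line bundle for which our points are small, in the manner of Szpiro, Ullmo and Zhang \cite{SUZ}.

\begin{lemma}\label{lem:perturb}
Let $\varphi\colon B\to\PP^1$ be a map of degree $n\geq1$ defined over $K$, and let $\theta$ be a positive integer. Then all but finitely many $t\in B(\Kb)$ satisfy
\[
  H_r(t)\geq\frac{h(\varphi(\alpha))+\frac12\theta\,\overline{\mathcal M}^2}{n+\theta}-\frac{h(\varphi(t))+1}{\theta}.
\]
\end{lemma}

\begin{proof}
Pass to a regular model that dominates the model of \S\ref{sec:metric} and on which $\varphi$ extends to a morphism. Let $\overline{\mathcal L}$ be the pullback of $\mathcal O(1)$ with the Fubini--Study metric. It is semipositive, $\overline{\mathcal L}^2=n/2\geq0$, and
\[
  h\circ\varphi\leq h_{\overline{\mathcal L}}\leq h\circ\varphi+\tfrac12\log2 .
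\]
On the new model, the divisor of the section $1$ of $\mathcal M$ is the closure of $\alpha$ plus an effective vertical divisor $V$. Hence
\[
  \overline{\mathcal L}\cdot\overline{\mathcal M}
  =h_{\overline{\mathcal L}}(\alpha)+\overline{\mathcal L}\cdot V+\sum_{v\mid\infty}n_v\int g_v\,c_1(\overline{\mathcal L})\geq h(\varphi(\alpha)).
\]
Apply Theorem~\ref{thm:zhang} to $\overline{\mathcal L}+\theta\overline{\mathcal M}$ with $\varepsilon=\frac12$. For all but finitely many $t$, it gives
\[
  h(\varphi(t))+\theta H_r(t)\geq\frac{2\theta\,h(\varphi(\alpha))+\theta^2\,\overline{\mathcal M}^2}{2(n+\theta)}-1 .
\]
It remains to divide by $\theta$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $t_1,t_2,\dotsc$ be distinct exceptional parameters, and let $a^{(i)}$ be a relation at $t_i$. If $a^{(i)}/|a^{(i)}|$ converges to $u$, then
\[
  \liminf_{i\to\infty}H_r(t_i)\geq\frac{q_\alpha(u)}{q(u)} .
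\]
\end{proposition}

\begin{proof}
Let $T$ be a large integer and choose $b\in\Z^m$ with $|b-Tu|\leq1$. By \eqref{eq:compare},
\[
  \deg\varphi_b=2q(u)T^2+O(T),\qquad h(\varphi_b(\alpha))=2q_\alpha(u)T^2+O(T),
\]
and $q(u)>0$ by (A). For $i$ large in terms of $T$, we have $\dist(b,\R a^{(i)})\leq2$. Then $h(\varphi_b(t_i))\leq10c_1$ by \eqref{eq:compare} and \eqref{eq:tube}. Lemma~\ref{lem:perturb} with $\theta=\lceil\sqrt T\rceil$ gives
\[
  \liminf_{i\to\infty}H_r(t_i)\geq\frac{h(\varphi_b(\alpha))+\frac12\theta\,\overline{\mathcal M}^2}{\deg\varphi_b+\theta}-\frac{10c_1+1}{\theta}.
\]
The number $\overline{\mathcal M}^2$ does not depend on $T$, so the right-hand side tends to $q_\alpha(u)/q(u)$ as $T\to\infty$.
\end{proof}

\section{Intersection bound}

We keep the notation of \S\ref{sec:setting} and \S\ref{sec:integrality}.

\begin{theorem}\label{thm:main}
Assume \textup{(A)} and \textup{(B)}, let $S$ be a finite set of places containing the archimedean ones, and let $\varepsilon>0$. For all but finitely many exceptional parameters $t$, every relation $a$ at $t$ satisfies
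\[
  I_S(t)\geq\frac{q_\alpha(a)}{q(a)}-\varepsilon .
\]
In particular, only finitely many exceptional parameters are $S$-integral with respect to $\alpha$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that the inequality fails for a sequence of distinct exceptional parameters $t_i$ with relations $a^{(i)}$. Passing to a subsequence, we may assume that $a^{(i)}/|a^{(i)}|$ converges to some $u$. Then
\[
  \limsup_{i\to\infty} I_S(t_i)\leq\frac{q_\alpha(u)}{q(u)}-\varepsilon .
\]
For every $0<r<\rho$, Proposition~\ref{prop:lower}, inequality \eqref{eq:upper} and Corollary~\ref{cor:tail} give
\[
  \frac{q_\alpha(u)}{q(u)}\leq\liminf_{i\to\infty}H_r(t_i)\leq\frac{q_\alpha(u)}{q(u)}-\varepsilon+Cr^\kappa ,
\]
with $C$ independent of $r$. This is false for small $r$, which proves the first assertion. Both forms are positive definite, so $q_\alpha/q$ has a positive minimum. Taking $\varepsilon$ below this minimum gives the second assertion. \qed

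\subsection{Prime factors}

Let $K=\Q$ and $B=\PP^1$, and write $\alpha=(\alpha_0:\alpha_1)$ with coprime integers. For an algebraic parameter $t$, let $\Phi_t\in\Z[X,Y]$ be the primitive irreducible form that vanishes at $t$.

\begin{corollary}\label{cor:prime}
There is a constant $c>0$ such that, for every finite set $S$ of primes, the part of $|\Phi_t(\alpha_0,\alpha_1)|$ prime to $S$ is at least $\exp(c\deg\Phi_t)$ for all but finitely many exceptional $t$. In particular, the greatest prime factor of $\Phi_t(\alpha_0,\alpha_1)$ tends to infinity.
\end{corollary}

\begin{proof}
Take $\mathcal B=\PP^1_\Z$. By Gauss's lemma, $I_{S\cup\{\infty\}}(t)\deg\Phi_t$ is the logarithm of the part prime to $S$. Any $c<\min(q_\alpha/q)$ will do.
\end{proof}

For $m=1$, the forms $\Phi_t$ are the irreducible factors of the division polynomials evaluated along the section. Silverman's theorem on primitive divisors \cite{Sil88} provides a new prime for the value of each division polynomial of large index. The corollary provides large primes for every factor separately.

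\subsection{Abelian schemes}

\begin{corollary}\label{cor:abelian}
Let $\mathcal A$ be an abelian scheme over $B^\circ$, with generic fibre $A$, and let $P$ be a section. Assume that all geometric endomorphisms of $A$ are defined over $K(B)$, and that $A$ has no isotrivial elliptic quotient. Let $\Sigma$ be the set of $t\in B^\circ(\Kb)$ such that $P(t)$ is killed by a nonzero endomorphism of $\mathcal A$. If $\alpha\in B^\circ(K)$ is not in $\Sigma$, then only finitely many points of $\Sigma$ are $S$-integral with respect to $\alpha$.
\end{corollary}

\begin{proof}
We use a theorem of Barroero and Capuano \cite[Theorem~1.1]{BC20}: if an irreducible curve in $\mathcal A$, defined over $\Kb$, lies in no proper subgroup scheme, even after a finite base change, then it meets the union of the flat subgroup schemes of codimension at least two in a finite set. Since $\alpha\notin\Sigma$, this applies to $P(B^\circ)$. So we need only consider endomorphisms $f$ whose image has dimension one.

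The elliptic quotients of $A$ fall into finitely many isogeny classes. Let $E$ represent one of them, let $\pi_1,\dotsc,\pi_m$ be a basis of $\Hom(A,E)$, and put $P_i=\pi_i(P)$. If $f(A)$ is isogenous to $E$, then $f$ followed by an isogeny onto $E$ is a nonzero combination of the $\pi_i$. So $f(P(t))=0$ makes $t$ exceptional for $P_1,\dotsc,P_m$. A relation at $\alpha$, composed with a nonzero homomorphism $E\to A$, would put $\alpha$ in $\Sigma$. Thus (B) holds, and so does (A) since $E$ is not isotrivial. Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Multiplicative relations}

For nonzero functions $f_1,\dotsc,f_m$ on $B$ and $b\in\Z^m$, write $f^b=f_1^{b_1}\dotsm f_m^{b_m}$. Let $B^\circ$ now be the complement of their zeros and poles. A relation at $t$ is a nonzero $a$ with $f^a(t)=1$, and we define exceptional parameters and $N(t)$ as before.

\begin{theorem}\label{thm:torus}
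Let $f_1,\dotsc,f_m\in K(B)^\times$ be multiplicatively independent modulo constants, and assume that $\alpha\in B^\circ(K)$ is not exceptional. Then Theorem~\ref{thm:main} holds with $q(a)=\deg f^a$ and $q_\alpha(a)=h(f^a(\alpha))$.
\end{theorem}

\begin{proof}
We go through the ingredients of the previous proof.

\emph{Heights.} Put $\varphi_b=f^b$ and $q_t(b)=h(f^b(t))$. By the product formula, $q$ and $q_t$ extend to seminorms on $\R^m$. The hypotheses say that $q$ and $q_\alpha$ are norms. Exceptional parameters have bounded height \cite[Theorem~1]{BMZ}, so \eqref{eq:tube} is replaced by $q_t(u)\leq c_1\dist(u,\R a)$. In Proposition~\ref{prop:lower} we now have $\deg\varphi_b=Tq(u)+O(1)$ and $h(\varphi_b(\alpha))=Tq_\alpha(u)+O(1)$. The proof goes through with the same $\theta$.

\emph{Local heights.} For $R\neq0,1$, put $\lambda_w(R)=\log^+|R|_w-\log|1-R|_w$. Then \eqref{eq:decomposition} follows from the product formula, and $\lambda_w\geq0$ at finite places. At an archimedean place, expanding the Vandermonde determinant gives
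\[
  \prod_{i<l}|R_i-R_l|\leq M!\prod_{i<l}\max(|R_i|,|R_l|).
\]
So $\sum_{i\neq l}\lambda_w(R_i/R_l)\geq-2M\log M$, which replaces \eqref{eq:elkies}.

\emph{Colouring.} We prove Lemma~\ref{lem:colour} under the extra hypothesis that $c=b-b'$ satisfies $\dist(c,\R a)\leq r_0$ for some relation $a$ at $s$. This is enough for Proposition~\ref{prop:count}, where we may assume $Q\geq1/r_0$. It suffices to show that $|f^c(s)-1|_v\leq\frac13$.

If $v$ is archimedean, choose holomorphic logarithms $\ell_i$ of the $f_i$ on $U_v$. Since $\sum_ia_i\operatorname{Re}\ell_i(s)=0$, we have $\sum_ic_i\operatorname{Re}\ell_i(s)=O(r_0)$. Cut $\R/2\pi\Z$ into arcs of length at most $\frac1{10}$ and colour $b$ by the arc containing $\sum_ib_i\operatorname{Im}\ell_i(\alpha)$. Then $\sum_ic_i\operatorname{Im}\ell_i(s)$ is within $\frac1{10}+O(r_0)$ of $2\pi\Z$. The claim follows for small $r_0$.

If $v$ is finite, shrink $U_v$ so that $f_i=\varpi^{e_i}\tilde f_i$ with $e_i\in\Z$ and $|\tilde f_i|_v=1$ on $U_v$. Choose $k\geq1$, and shrink again, so that $|\tilde f_i^{\,k}-1|_v\leq\frac13$ on $U_v$. Colour $b$ by its class modulo $k$. Since $\sum_ia_ie_i=0$, the integer $\sum_ic_ie_i$ is $O(r_0)$, hence zero for small $r_0$. Thus $f^c(s)=\tilde f^c(s)$, and the claim follows.

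\emph{The closest conjugate.} Let $a$ be a relation of norm $N$ at $s\in U_v$. Then $f^a(\alpha)=\prod_i(f_i(\alpha)/f_i(s))^{a_i}$. So either $N|z_v(s)|_v\geq1$ or $|f^a(\alpha)-1|_v\leq CN|z_v(s)|_v$. Since $f^a(\alpha)\neq1$, the theorems of Baker \cite{Bak} and Yu \cite{Yu} give $|f^a(\alpha)-1|_v\geq(3N)^{-C}$. This replaces Proposition~\ref{prop:separation}.

The remaining steps are unchanged.
\end{proof}

For $B=\PP^1$, $m=1$ and $f_1$ the coordinate, this is the theorem of \cite{BIR} on roots of unity. For a case with $m=2$, take the functions $t$ and $1-t$ and the point $\alpha=3$. Among the algebraic numbers $t\neq0,1$ for which $t$ and $1-t$ are multiplicatively dependent, only finitely many have the property that $t-3$ is an $S$-unit.

\section{Concluding remarks}\label{sec:remarks}

\subsection{The hypothesis on $\alpha$}

Assumption (B) cannot be dropped. Suppose that (A) holds and that $a$ is a relation at $\alpha$. Take $S$ to contain the primes above $2$, and so large that the family and its sections spread out along $\bar\alpha$ outside $S$. If $t$ meets $\alpha$ at a prime outside $S$, then $P_a(t)$ lies in a kernel of reduction in odd characteristic, so it is not a torsion point of even order. The parameters at which $P_a$ has even order are therefore all $S$-integral. There are infinitely many of them, because the map $\beta_a$ is generically a submersion when $q(a)>0$ \cite{CDMZ}.

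\subsection{Logarithmic equidistribution}

Corollary~\ref{cor:tail} says that a logarithmic singularity at $\alpha$ is uniformly integrable over the Galois orbits of exceptional parameters. So whenever such orbits converge weakly at an archimedean place, as in \cite{DM20,DM24}, they also converge against test functions with a logarithmic pole at $\alpha$. Autissier's example \cite{Aut} shows that small height alone does not imply a statement of this kind.

\subsection{Higher dimension}

Ih's conjecture remains open for general divisors on abelian varieties and tori of dimension at least two over number fields. It is known for essentially atoral hypersurfaces in tori \cite{DH}, and an analogue for abelian varieties holds over function fields \cite{dJLoS}. A related archimedean question is raised in \cite{dJLaS}.

The step of our proof that has no known counterpart there is Proposition~\ref{prop:separation}. On a curve, a point close to the divisor is close to one fixed algebraic point, and linear forms in logarithms apply. In higher dimension, the nearest point of the divisor moves with the torsion point. Already for the sums $1+2\cos(2\pi a/p)+2\cos(2\pi b/p)$, with $p$ prime, a lower bound of the form $\exp(-o(p))$ is a conjecture \cite{Che}.

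\end{document}
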